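\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate,geometry,hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fw}{\mathfrak w}

\newtheorem*{cor*}{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{Ques*}{Question}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{prop}[Th]{Proposition}
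\newtheorem{cor}[Th]{Corollary}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\theoremstyle{definition}
\newtheorem{definition}[Th]{Definition}

\begin{document}
\title{On computing the $p$-class groups of $p$-extensions in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime, let $k$ be a fixed number field, and let $F$ be a number field of bounded degree whose Galois closure becomes a $p$-extension over $k$.
We show that the $p$-part of the class group of $F$, and the units of $F$ modulo $p$-th powers, can be computed in expected polynomial time once the primes dividing the discriminant are known.
No unproved hypothesis is used.
This covers the pure fields $\QQ(m^{1/p})$ and the cyclic fields of degree $p$, and extends to every $p$ the work of J.~Lagarias and W.~Bosma--P.~Stevenhagen on quadratic fields.
For fixed $p\geq 5$ and $r$, we also decide in expected time polynomial in $\log N$ whether Mazur's Eisenstein Hecke algebra of prime level $N$ has rank at least $r$.
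\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsubsection*{\textsc{Background and motivation}}
Let $F$ be a number field of fixed degree, with discriminant $\Delta_F$ and class group $\Cl(F)$.
No classical algorithm is known which computes $\Cl(F)$ in time polynomial in $\log|\Delta_F|$.
The general unconditional algorithms in \cite{Len92} take exponential time.
The algorithm of J.~Buchmann \cite{Buc90} is subexponential under the generalized Riemann hypothesis and a smoothness assumption, and the polynomial time algorithm of S.~Hallgren \cite{Hal05} needs a quantum computer.

There is one classical exception.
Gauss showed how to extract square roots in the class group of a quadratic field by reducing ternary quadratic forms, and D.~Shanks \cite{Sha71} used this to compute the $2$-part of the class group.
J.~Lagarias \cite{Lag80a, Lag80b} proved that the method runs in polynomial time when one is given the primes dividing the discriminant and a quadratic non-residue modulo each of them.
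With the same data, he decided in polynomial time whether the negative Pell equation is soluble.
W.~Bosma--P.~Stevenhagen \cite{BS96} gave a streamlined algorithm for the $2$-class group, which runs in random polynomial time given the factorization.
It is natural to ask whether this is a feature of quadratic fields or of genus theory in general.

\begin{Ques*}
Let $p$ be a prime.
Given the ramified primes, can one compute in polynomial time the $p$-part of the class group of a cyclic field of degree $p$, of a pure field $\QQ(m^{1/p})$, or of any $p$-extension of bounded degree?
\end{Ques*}

For cyclic extensions of degree $p$, G.~Gras \cite{Gra73} described the $p$-class group by a filtration whose steps are governed by norm residue symbols.
F.~Gerth \cite{Ger76} obtained explicit formulae for $3$-ranks in the same spirit.
To pass from one step to the next, one has to solve norm equations.
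For pure fields, K.~Schaefer--E.~Stubley \cite{SS19} filter the relevant Galois modules and obtain numerical criteria which bound the $p$-rank.
These works do not address the running time, and we know of no earlier answer to the question for an odd prime $p$.

A related problem comes from modular forms.
Let $p\geq 5$ and let $N\equiv 1\pmod p$ be prime.
B.~Mazur \cite{Maz77} asked what can be said about the $\ZZ_p$-rank $g_p(N)$ of the cuspidal Hecke algebra of weight $2$ and level $\Gamma_0(N)$, completed at the Eisenstein prime above $p$.
L.~Merel \cite{Mer96} proved that $g_p(N)\geq 2$ if and only if $\prod_{a=1}^{(N-1)/2}a^a$ is a $p$-th power modulo $N$, and E.~Lecouturier \cite{Lec21} found a criterion of the same kind for $g_p(N)\geq 3$.
These expressions have about $N$ terms.
The rank is described in terms of Galois deformations by F.~Calegari--M.~Emerton \cite{CE05}, and in terms of Massey products by P.~Wake--C.~Wang-Erickson \cite{WWE20}.
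The first of these products is a cup product, which comes down to a power residue symbol.
The higher ones involve non-abelian fields whose discriminants grow with $N$.

\subsubsection*{\textsc{Our results and proof techniques}}
We answer the question in the affirmative.
Fix a prime $p$, a number field $k$, and an integer $n$.
Call a number field $F$ \emph{admissible} if $[F:\QQ]\leq n$ and $[\widetilde Fk:k]$ is a power of $p$, where $\widetilde F$ is the Galois closure of $F$ over $\QQ$.
An admissible field is given to our algorithms by an order, together with the list of primes dividing the discriminant of that order.
The algorithms always return a correct answer, and they use randomness only to factor polynomials over finite fields.

\subsubsection*{\underline{\emph{Class groups and units}}}

\begin{lthm}[Theorem~\ref{class group theorem}]
\label{thm A}
Given an admissible field $F$, one can compute in expected polynomial time
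\begin{enumerate}[\textup{(}i\textup{)}]
\item the structure of $\Cl(F)[p^\infty]$, together with ideals whose classes form a basis;
\item the coordinates in this basis of the $p$-primary part of the class of any given ideal;
\item generators for the image of $\cO_F^\times$ in $F^\times/F^{\times p}$.
\end{enumerate}
\end{lthm}

With $k=\QQ$, the theorem applies to all Galois fields of a given $p$-power degree and to their subfields.
With $k=\QQ(\zeta_p)$ it gives the following, whose last assertion for $p=2$ concerns the negative Pell equation.

\begin{cor*}[Corollary~\ref{pure corollary}]
Given the factorization of an integer $m>1$ which is not a $p$-th power, one can compute the $p$-class groups of $\QQ(m^{1/p})$ and $\QQ(\zeta_p,m^{1/p})$ in expected time polynomial in $\log m$.
In the same time one can decide whether $\zeta_p$ is the norm to $\QQ(\zeta_p)$ of a unit of $\QQ(\zeta_p,m^{1/p})$.
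\end{cor*}

\subsubsection*{\underline{\emph{The Eisenstein ideal}}}

\begin{lthm}[Theorem~\ref{eisenstein theorem}]
\label{thm B}
Fix a prime $p\geq 5$ and an integer $r\geq 1$.
Given a prime $N\equiv 1\pmod p$, one can decide whether $g_p(N)\geq r$ in expected time polynomial in $\log N$.
\end{lthm}

\subsubsection*{\underline{\emph{Selmer groups}}}
Both theorems are deduced from the next one, in which the ideals are not required to be factored.

\begin{lthm}[Theorem~\ref{selmer theorem}]
\label{thm C}
Given an admissible field $F$ and fractional ideals $\fa_1,\ldots,\fa_t$, one can compute in expected polynomial time generators for the group of all $\beta\in F^\times/F^{\times p}$ such that $(\beta)$ is a product of powers of the $\fa_i$ and the $p$-th power of an ideal.
\end{lthm}

The natural replacement for the reduction of ternary forms is the algorithm of G.~Ivanyos--L.~R\'onyai--J.~Schicho \cite{IRS12} for splitting matrix algebras; see also \cite{CFOSS15, ILR13}.
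There are two obstacles to using it.
First, it runs in polynomial time only over a base field of bounded discriminant.
P.~Kutas \cite{Kut19} removed this restriction for quaternion algebras over quadratic fields, but in general one cannot climb a tower of cyclic extensions with it.
Second, it calls a factoring oracle, whereas the ideals met during a class group computation have unknown factorization.

To avoid the first obstacle, we never change the base field.
Put $L=\widetilde Fk$ and $G=\Gal(L/k)$.
Since $G$ is a $p$-group, any finite $\Fp[G]$-module is exhausted by taking $G$-invariants of successive quotients, at most $|G|$ times.
For cyclic $G$, this is the kind of filtration used in \cite{Gra73}.
We apply it to a Selmer group of $L$, and show that each step only requires splitting crossed product algebras whose centre is $k$.
To avoid the second obstacle, we carry along with each $2$-cocycle a trivialization of its divisor.
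This yields an order which is already maximal at every prime that we do not know.

\subsubsection*{\textsc{Future Directions}}
The exponents in our running times depend on the fixed data, and we have not tried to make the algorithms practical.
In particular, Theorem~\ref{thm B} is a statement for each fixed $r$.
It would be interesting to compute $g_p(N)$ in time polynomial in both $\log N$ and $g_p(N)$.
Our method also says nothing about the $p$-class group when the Galois group acts through a varying irreducible representation, as it does for the $2$-class groups of non-Galois cubic fields.

\subsubsection*{\textsc{Organization}}
Section~\ref{sec: prelim} collects standard algorithms and some elementary lemmas.
Section~\ref{sec: selmer} contains the main argument and proves Theorem~\ref{thm C}.
Theorems~\ref{thm A} and~\ref{thm B} are proved in Sections~\ref{sec: class group} and~\ref{sec: eisenstein}.

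\section{Preliminaries}
\label{sec: prelim}

An admissible field remains admissible when $k$ is enlarged.
We therefore assume that $k$ is Galois over $\QQ$ and contains $\zeta_{4p}$.
In particular, $k$ is totally imaginary.

A quantity is \emph{bounded} if it is bounded in terms of the fixed data.
All fields and algebras below have bounded dimension over $\QQ$.
They are given by multiplication tables, and lattices in them are given by $\ZZ$-bases.
A computation is \emph{efficient} if its output is always correct and of polynomial size, and its expected running time is polynomial.
A bounded number of efficient computations can be composed.
``Ideal'' means non-zero fractional ideal.

For a number field $F$ with group of ideals $I(F)$, set
\[
W(F)=F^\times/F^{\times p},\qquad J(F)=I(F)/I(F)^p.
\]
We write these $\Fp$-vector spaces additively and represent their elements by numbers and ideals.
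Let $\Sel(F)$ be the kernel of $\dv\colon W(F)\to J(F)$.
Sending $\beta$ to the class of $(\beta)^{1/p}$ gives the exact sequence
\begin{equation}
\label{selmer sequence}
0\longrightarrow \cO_F^\times/\cO_F^{\times p}\longrightarrow \Sel(F)\longrightarrow \Cl(F)[p]\longrightarrow 0.
\end{equation}
The \emph{relations} among vectors $x_1,\ldots,x_t$ are the tuples $(e_i)\in\Fp^t$ with $\sum e_ix_i=0$.
Once relations can be computed, so can bases, coordinates, and matrices of linear maps.
For multiplicative cochains we use the conventions
\[
(d\gamma)_g=g(\gamma)/\gamma,\qquad (dw)_{g,h}=w_g\,g(w_h)/w_{gh}.
\]

We shall use the following known results.

\begin{Th}
\label{tools}
In bounded dimension, each of the following can be done efficiently.
\begin{enumerate}[\textup{(}i\textup{)}]
\item Factor a polynomial over a number field.
In particular, extract $p$-th roots, and compute composita, Galois closures, and Galois groups.
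\item Compute sums, products, intersections, quotients, left orders, and Smith normal forms of lattices.
\item Given an order in a semisimple $\QQ$-algebra and a prime $q$, find an overorder of $q$-power index which is maximal at $q$.
Given $\cO_F$ and $q$, find the primes above $q$ and compute their valuations.
\item Given a lattice with rational Gram matrix and a bounded $C$, list the vectors whose length is at most $C$ times the minimum.
\item Given $\cO_F$ and an ideal $\fa$, find a non-zero $\alpha\in\fa$ such that the integral ideal $\alpha\fa^{-1}$ has norm $O(|\Delta_F|^{1/2})$.
\end{enumerate}
\end{Th}

\begin{proof}
See \cite{Len92} for (i), (ii), and the commutative case of (iii), and \cite{IR93} for orders in semisimple algebras.
Parts (iv) and (v) follow from lattice basis reduction \cite{LLL82}.
\end{proof}

\begin{definition}
A number field $F$ is \emph{prepared} if $\cO_F$ and the primes dividing $\Delta_F$ have been computed.
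\end{definition}

By Theorem~\ref{tools}(iii), a field can be prepared efficiently as soon as we have an order which is maximal outside a known finite set of primes.
This applies to the admissible field $F$ in our input.
It also applies to $L=\widetilde Fk$.
Indeed, the ring generated by $\cO_k$ and the conjugates of $\cO_F$ is \'etale, hence maximal, at every prime not dividing $\Delta_k\Delta_F$.

The first lemma lets us replace the computation of an obstruction by a test for its vanishing.

\begin{Lemma}
\label{small codimension}
Let $U\subseteq\Fp^t$ be a subspace of codimension at most $c$.
A basis of $U$ can be found with at most $tp^c$ tests for membership in $U$.
\end{Lemma}

\begin{proof}
Keep a list $E$ of vectors which are independent modulo $U$, initially empty.
It always has at most $c$ members.
For each standard basis vector $e$ in turn, test every vector of $e+\langle E\rangle$.
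If one of them lies in $U$, record it.
Otherwise, add $e$ to $E$.
At the end, the recorded vectors and $E$ together form a basis of $\Fp^t$, so the recorded vectors form a basis of $U$.
\end{proof}

\begin{Lemma}
\label{ideal lemma}
Let $F$ be prepared.
One can efficiently decide whether an ideal is a $p$-th power, and find its $p$-th root if it is.
One can efficiently compute the relations among given elements of $J(F)$.
\end{Lemma}

\begin{proof}
After separating the numerator from the denominator and removing the primes dividing $\Delta_F$, we may assume that the ideal $\fa$ is integral and prime to $\Delta_F$.
Compute a basis $(\omega_i)$ of $\cO_F$ with $\fa=\bigoplus d_i\ZZ\omega_i$ and $d_i>0$.
If $\fq$ is an unramified prime of degree $f$ above $q$, then $\cO_F/\fq^a\cong(\ZZ/q^a\ZZ)^f$ as a group.
So $\fa$ is a $p$-th power if and only if every $d_i$ is.
\medskip

\emph{Claim:} If $\fa=\fb^p$, then $\fb=\bigoplus d_i^{1/p}\ZZ\omega_i$.
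\medskip

\emph{Justification:}
It suffices to check this after tensoring with $\ZZ_q$, for $q\nmid\Delta_F$.
Consider the lattice $\sum_{j\geq 0}q^j(\cO_F\cap q^{-pj}\fa)$.
For $a\geq 0$ we have
\[
\min_{j\geq 0}\big(j+\max(0,pa-pj)\big)=a.
\]
Computing the lattice one prime above $q$ at a time gives the left side of the claim.
Computing it one basis vector $\omega_i$ at a time gives the right side.
\medskip

For the relations we use factor refinement, as in \cite{BDS93}.
Begin with the list of numerators and denominators of the given ideals.
While two members $\fa,\fb$ have $\fd=\fa+\fb\neq\cO_F$, replace them by $\fa\fd^{-1},\fd,\fb\fd^{-1}$ and discard unit ideals.
Each replacement at least halves the product of the norms.
After polynomially many steps, the given ideals are expressed as products of powers of pairwise coprime ideals $\fc_j$.
A product $\prod\fc_j^{m_j}$ is a $p$-th power if and only if $p\mid m_j$ for each $j$ such that $\fc_j$ is not a $p$-th power.
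These are linear conditions.
\end{proof}

\begin{Lemma}
\label{descent lemma}
Let $L/E$ be a Galois extension of number fields of bounded degree, with group $H$.
The map $W(E)\to W(L)^H$ has bounded kernel and bounded cokernel.
One can efficiently list all preimages in $W(E)$ of a given element of $W(L)$.
\end{Lemma}

\begin{proof}
Let $\beta,\gamma\in L^\times$.
Then $\beta\gamma^{-p}\in E$ if and only if the cocycle $w=d\gamma$ satisfies $w^p=d\beta$.
There are at most $p^{|H|}$ cochains $w$ with $w^p=d\beta$, and we list them by extracting roots.
For each one which is a cocycle, the linear equations $h(\gamma)=w_h\gamma$ have a non-zero solution by Hilbert's Theorem~90, unique up to $E^\times$.
The resulting elements $\beta\gamma^{-p}$ represent all the preimages.
In particular, the kernel is bounded.

If the class of $\beta$ is $H$-invariant, then some cochain $w$ with $w^p=d\beta$ exists.
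The class of $dw$ in $H^2(H,\mu_p(L))$ depends only on the class of $\beta$, and does so additively.
It vanishes exactly when $w$ can be chosen to be a cocycle.
So the cokernel embeds in $H^2(H,\mu_p(L))$.
\end{proof}

Finally, we record what is needed about the fixed field $k$.

\begin{Lemma}
\label{base field lemma}
There is a finite set $S_0$ of primes, depending only on $k$, such that one can efficiently
\begin{enumerate}[\textup{(}i\textup{)}]
\item compute the relations among given elements of $W(k)$;
\item given an ideal $\fc$ of $k$, find $b_\fc\in k^\times$ such that $(b_\fc)$ and $\fc$ agree outside $S_0$;
\item given a finite set of primes $S\supseteq S_0$, find generators of the subgroup $k(S,p)\subseteq W(k)$ of classes whose valuations outside $S$ are divisible by $p$.
\end{enumerate}
The same holds for any other fixed number field in place of $k$.
\end{Lemma}

\begin{proof}
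For (i), Lemma~\ref{ideal lemma} gives the space of linear combinations which lie in $\Sel(k)$.
Since $\Sel(k)$ is a fixed finite group, the relations have bounded codimension in this space.
We find them by Lemma~\ref{small codimension}, testing membership by extracting a $p$-th root.

Part (ii) is Theorem~\ref{tools}(v), where $S_0$ consists of the primes up to the bound occurring there.

For (iii), take the $b_v$ for the primes $v$ of $k$ above $S$, together with fixed generators of the $S_0$-units.
If $(b)$ agrees with $\fc^p$ outside $S$, then dividing $b$ by $b_\fc^p$ and by suitable powers of the $b_v$ leaves an $S_0$-unit.
\end{proof}

\section{\texorpdfstring{Selmer groups of $p$-extensions via Galois cohomology}{Selmer groups of p-extensions via Galois cohomology}}
\label{sec: selmer}

\emph{Basic Notation.}
In this section, $L$ is a prepared field of bounded degree which is Galois over $\QQ$ and contains $k$, and $G=\Gal(L/k)$ is a $p$-group of order $\nu$.
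We write $W=W(L)$.
The letter $S$ denotes a given finite set of primes containing $S_0$ and all the primes dividing $\Delta_L$.
Its size is not assumed to be bounded.

For an $\Fp[G]$-module $X$, define
\begin{equation}
\label{filtration}
X_0=0,\qquad X_{i+1}=\{x\in X\ :\ (g-1)x\in X_i\textrm{ for all }g\in G\}.
\end{equation}
Thus $X_i$ is the submodule killed by the $i$-th power of the augmentation ideal.
This ideal is nilpotent and $\Fp[G]$ has dimension $\nu$, so $X_\nu=X$.
We use this filtration twice, first to find relations in $W$ and then to find elements of $W$.

\subsection{Relations modulo \texorpdfstring{$p$}{p}-th powers}
The usual way to find relations in $W$ is to evaluate power residue symbols at auxiliary primes, and the usual guarantee that small primes suffice is the generalized Riemann hypothesis.
The action of $G$ gives an unconditional substitute.

\begin{prop}
\label{relations prop}
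One can efficiently compute the relations among given elements $\beta_1,\ldots,\beta_t$ of $W$.
\end{prop}

\begin{proof}
Let $\varphi\colon T=\Fp[G]^t\to W$ be the $G$-linear map sending the standard generators to the $\beta_j$.
It suffices to compute $K=\ker\varphi$.
We compute the terms $K_i$ of the filtration \eqref{filtration} in turn.

Suppose that $K_i$ is known.
Linear algebra gives
\[
T'=\{x\in T\ :\ (g-1)x\in K_i\textrm{ for all }g\in G\}.
\]
Then $K_{i+1}=K\cap T'$ and $\varphi(T')\subseteq W^G$.
Let $T''$ consist of the $x\in T'$ for which $\varphi(x)$ comes from $W(k)$.
It contains $K_{i+1}$.
By Lemma~\ref{descent lemma}, $T''$ has bounded codimension in $T'$ and membership in it can be tested.
Lemma~\ref{small codimension} gives a basis $(x_j)$ of $T''$.

Use Lemma~\ref{descent lemma} again to find preimages $b_j\in W(k)$ of the $\varphi(x_j)$, and to list the elements $a_l$ of the kernel of $W(k)\to W$.
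Now $\sum e_jx_j\in K$ if and only if $\sum e_jb_j$ lies in the span of the $a_l$.
Hence $K_{i+1}$ can be read off from the relations among the $b_j$ and the $a_l$, which are given by Lemma~\ref{base field lemma}(i).
\end{proof}

\subsection{Splitting a \texorpdfstring{$2$}{2}-cocycle}
For $z\in Z^2(G,L^\times)$, write $[z]\in\Br(k)$ for its class.
The search for an element of rank one in the next proof is the method of \cite{IRS12, ILR13, CFOSS15}.
We give the argument in full because we need to know that nothing is factored.

\begin{prop}
\label{splitting prop}
Suppose we are given $z\in Z^2(G,L^\times)$ and ideals $(\fw_g)_{g\in G}$ of $L$ such that
\begin{equation}
\label{divisor trivialization}
(z_{g,h})=\fw_g\,g(\fw_h)\,\fw_{gh}^{-1}\quad\textrm{outside }S.
\end{equation}
Then $[z]$ is trivial at every place of $k$ not above $S$, and one can efficiently decide at which primes above $S$ it is trivial.
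If it is trivial at all of them, one can efficiently find a cochain $w\colon G\to L^\times$ with $dw=z$.
\end{prop}

\begin{proof}
Let $A=\bigoplus_gLu_g$ be the crossed product, in which $u_gx=g(x)u_g$ for $x\in L$ and $u_gu_h=z_{g,h}u_{gh}$.
It is a central simple $k$-algebra of degree $\nu$ with class $[z]$.
Its identity is $z_{1,1}^{-1}u_1$.
\medskip

\underline{Step 1: a maximal order.}
\medskip

Let $M=\bigoplus_g\fw_g^{-1}u_g$, and let $v$ be a prime of $k$ not above $S$.
Choose generators $t_g$ of the $\fw_g$ in the semilocal ring $\cO_L\otimes\cO_{k,v}$.
The elements $t_g^{-1}u_g$ form a basis of $M_v$ over this ring, and by \eqref{divisor trivialization} their cocycle has unit values.
As $v$ is unramified in $L$, the units of $\cO_L\otimes\cO_{k,v}$ have trivial $H^2$.
Hence $M_v$ is a ring isomorphic to $\End_{\cO_{k,v}}(\cO_L\otimes\cO_{k,v})$.
So $A$ is split at $v$ and $M_v$ is a maximal order.
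Since $k$ has no real place, this proves the first assertion.

The left order of $M$ is thus maximal outside $S$.
Applying Theorem~\ref{tools}(iii) at each prime of $S$, and adding the results, we obtain a maximal order $\Lambda$.
The algebra $A$ is split at a prime $v$ if and only if $\Lambda_v$ is self-dual for the reduced trace form; see \cite[\S25]{Rei03}.
This proves the second assertion.
\medskip

\underline{Step 2: an element of rank one.}
\medskip

Suppose that $A$ is split at every place.
By the Albert--Brauer--Hasse--Noether theorem, $A\cong\End_k(V)$ for a $k$-vector space $V$.
Under this isomorphism $\Lambda=\End_{\cO_k}(P)$ for an $\cO_k$-lattice $P\subseteq V$; see \cite[\S21]{Rei03}.
We use $V$ and $P$ only in the analysis.

Left multiplication on the right $L$-vector space $A$ gives an explicit embedding $A\to M_\nu(L)$, say $x\mapsto(x_{ij})$.
For each infinite place $v$ of $k$, choose one embedding $\iota_v\colon L\to\CC$ above it.
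Set
\[
\|x\|_v^2=\sum_{i,j}|\iota_v(x_{ij})|^2,\qquad \|x\|^2=\sum_v\|x\|_v^2.
\]
Every $v$ is complex, so $\iota_v$ induces an isomorphism $A_v\cong M_\nu(\CC)$.
By the Skolem--Noether theorem, $\|\cdot\|_v$ is the Hilbert--Schmidt norm for some hermitian metric on $V_v$.
\medskip

\emph{Claim:} There is a bounded $C$ such that, for every non-zero $x\in\Lambda$, there is $y\in\Lambda$ of rank one with $\|y\|\leq C\|x\|$.
\medskip

\emph{Justification:}
Give $\overline P=P/\ker(x|_P)$ the quotient metrics, and give $\overline P^{\,*}=\Hom_{\cO_k}(\overline P,\cO_k)$ the dual metrics.
The product of the covolumes of these two lattices depends only on $k$ and their rank.
By Minkowski's theorem, there are non-zero $\overline a\in\overline P$ and $\phi\in\overline P^{\,*}$ with $\|\overline a\|\,\|\phi\|\leq C$.
The map $x$ factors through $\overline P$, so we may define $y\in\End_{\cO_k}(P)$ by $y(b)=\phi(\overline b)\,x(\overline a)$.
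It has rank one, and
\[
\|y\|_v=\|\phi\|_v\,\|x(\overline a)\|_v\leq\|\phi\|_v\,\|\overline a\|_v\,\|x\|_v\leq C\|x\|_v
\]
for each $v$.
This proves the claim.
\medskip

The entries of the Gram matrix of $\Lambda$ are algebraic numbers of bounded degree and polynomial size.
By Liouville's inequality, its determinant is at worst exponentially small, and hence so is its least eigenvalue.
A rational approximation of polynomial precision therefore changes all lengths by a factor of at most $2$.
Apply the claim to a shortest vector $x$.
It follows that one of the vectors listed by Theorem~\ref{tools}(iv), with constant $4C$, is an element $y$ of rank one.
We recognize it by the condition $\dim_kAy=\nu$.
\medskip

\underline{Step 3: the cochain.}
\medskip

Comparing dimensions gives $Ay=Ly$.
So we can solve $u_gy=w_gy$ with $w_g\in L^\times$.
Computing $u_gu_hy$ in two ways gives $w_g\,g(w_h)=z_{g,h}w_{gh}$, which says that $dw=z$.
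\end{proof}

\subsection{Computing Selmer groups}
Let $J_S$ be the group of ideals of $L$ prime to $S$, modulo $p$-th powers.
Let $\dv_S\colon W\to J_S$ be the map which discards the primes above $S$.
The next proposition is the main step of the paper.

\begin{prop}
\label{main prop}
Given generators of a finite $G$-stable subspace $\cA\subseteq J_S$, one can efficiently compute a basis of
\[
X=\{x\in W\ :\ \dv_S(x)\in\cA\}.
\]
\end{prop}

\begin{proof}
The space $X$ is a finite $\Fp[G]$-module.
The filtration \eqref{filtration} has bounded length, so it suffices to pass efficiently from a basis of $Y=X_i$ to a basis of $X_{i+1}$.

Lemma~\ref{ideal lemma} and Proposition~\ref{relations prop} give a basis of $\cA$, the actions of $G$ on $\cA$ and $Y$, and the matrix of $\dv_S\colon Y\to\cA$.
By linear algebra, we obtain a basis of
\[
U=\{(a,c)\in\cA\times Z^1(G,Y)\ :\ \dv_S(c_g)=(g-1)a\textrm{ for all }g\in G\}.
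\]
There is a linear map
\[
\theta\colon X_{i+1}\longrightarrow U,\qquad x\longmapsto(\dv_S(x),dx).
\]
We determine its image, construct preimages, and find its kernel.
\medskip

\underline{Step 1: the obstruction.}
\medskip

Let $(a,c)\in U$.
Choose an ideal $\fa$ prime to $S$ representing $a$, and choose $y_g\in L^\times$ representing $c_g$.
In computations, we always take products of the fixed basis elements of $\cA$ and $Y$ with exponents in $\{0,\ldots,p-1\}$, so these representatives have polynomial size.
By the definition of $U$, there are ideals $\fw_g$ prime to $S$ with
\begin{equation}
\label{divisor of y}
(y_g)=g(\fa)\,\fa^{-1}\,\fw_g^p\quad\textrm{outside }S.
\end{equation}
We find them by Lemma~\ref{ideal lemma}.

Since $c$ is a cocycle, the values of $dy$ are $p$-th powers.
Define
\[
Z(y)=\{z\in Z^2(G,L^\times)\ :\ z^p=dy\},\qquad B(c)=\{[z]\ :\ z\in Z(y)\}\subseteq\Br(k)[p].
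\]
The set $Z(y)$ has at most $p^{\nu^2}$ elements, and we list them by extracting roots.
Replacing $y$ by $yt^p$ multiplies $Z(y)$ by $dt$, so $B(c)$ depends only on $c$.
Moreover,
\begin{equation}
\label{additivity}
0\in B(0)\quad\textrm{and}\quad B(c)+B(c')\subseteq B(c+c').
\end{equation}
Apply $d$ to \eqref{divisor of y}.
As the group of ideals is torsion-free, every $z\in Z(y)$ satisfies \eqref{divisor trivialization}.
So Proposition~\ref{splitting prop} applies to every $z\in Z(y)$.
\medskip

\emph{Claim:} The set $U'=\{(a,c)\in U\ :\ 0\in B(c)\}$ is a subspace, and a basis of it can be computed efficiently.
\medskip

\emph{Justification:}
Let $v_1,\ldots,v_s$ be the primes of $k$ above $S$.
For $0\leq j\leq s$, let $E_j$ be the set of triples $(a,c,\eta)$ such that $(a,c)\in U$ and $\eta\in B(c)$ is trivial at $v_1,\ldots,v_j$.
By \eqref{additivity}, $E_j$ is a subspace of $U\times\Br(k)[p]$.
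Let $U_j$ be its projection to $U$.
By Proposition~\ref{splitting prop}, we have $U_s=U'$, and membership in each $U_j$ can be tested efficiently.

Choose any cochain $z'$ with $z'^p=dy$.
Then $dz'$ is a $3$-cocycle with values in $\mu_p$.
Its class in $H^3(G,\mu_p)$ depends only on $c$, is additive in $c$, and vanishes if and only if $Z(y)$ is non-empty.
So $U_0$ has bounded codimension in $U$.
For $j\geq 1$, the space $E_j$ is the kernel of the local invariant $E_{j-1}\to\frac1p\ZZ/\ZZ$ at $v_j$.
So $U_j$ has codimension at most $1$ in $U_{j-1}$.
The claim follows from $s+1$ applications of Lemma~\ref{small codimension}.
\medskip

\underline{Step 2: constructing preimages.}
\medskip

Let $(a,c)\in U'$, and let $z\in Z(y)$ satisfy $[z]=0$.
Proposition~\ref{splitting prop} gives $w$ with $dw=z$.
Then $yw^{-p}$ is a $1$-cocycle with values in $L^\times$.
By Hilbert's Theorem~90, solving linear equations gives $\beta\in L^\times$ with
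\[
d\beta=yw^{-p}.
\]

Let $\fc$ be the part of $(\beta)\fa^{-1}$ prime to $S$.
By \eqref{divisor of y}, all the ideals $g(\fc)$ have the same class in $J_S$.
At any given prime their valuations are congruent modulo $p$, so their sum
\[
\fc_0=\sum_{g\in G}g(\fc)
\]
also has this class.
The ideal $\fc_0$ is $G$-invariant and prime to the ramified primes, so it is the extension of the ideal $\fc_0\cap k$ of $k$.
By Lemma~\ref{base field lemma}(ii), we find $b\in k^\times$ such that $b\cO_L$ agrees with $\fc_0$ outside $S$.

Let $x(a,c,z)\in W$ be the class of $\beta/b$.
It has $\dv_S=a$ and coboundary $c$.
Thus it lies in $X_{i+1}$, and $\theta(x(a,c,z))=(a,c)$.
\medskip

\underline{Step 3: these elements generate.}
\medskip

Let $x\in X_{i+1}$ be represented by $\beta$, and put $(a,c)=\theta(x)$.
Taking $y=d\beta$ and $z=1$ shows that $0\in B(c)$.
Together with Step~2, this proves that the image of $\theta$ is $U'$.

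Now suppose that $\theta(x)=0$, and represent the zero cocycle by $y=1$.
Then $d\beta=w'^{-p}$ for some cochain $w'$.
The cocycle $z=dw'$ lies in $Z(1)$ and has $[z]=0$.
Let $w$ and $\beta_0$ be the cochain and the number found for this $z$ in Step~2.
Since $dw=dw'$, we have $w'=w\cdot d\gamma$ for some $\gamma\in L^\times$.
Hence $d(\beta\gamma^p/\beta_0)=1$, that is, $\beta\gamma^p/\beta_0\in k^\times$.
So $x-x(0,0,z)$ comes from $W(k)$.
Its image under $\dv_S$ is zero and $L/k$ is unramified outside $S$, so it comes from $k(S,p)$.

It follows that $X_{i+1}$ is generated by
\begin{itemize}
\item one element $x(a,c,z)$ for each member $(a,c)$ of a basis of $U'$,
\item the boundedly many elements $x(0,0,z)$ with $z\in Z(1)$ and $[z]=0$, and
\item the images of the generators of $k(S,p)$ given by Lemma~\ref{base field lemma}(iii).
\end{itemize}
Proposition~\ref{relations prop} extracts a basis from these generators.
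\end{proof}

We now return to an admissible field $F$.
For ideals $\fa_1,\ldots,\fa_t$ of $F$, set
\[
\Sel(F;\fa_1,\ldots,\fa_t)=\{x\in W(F)\ :\ \dv(x)\textrm{ lies in the span of the }\fa_i\textrm{ in }J(F)\}.
\]

\begin{Th}
\label{selmer theorem}
Given an admissible field $F$ and ideals $\fa_1,\ldots,\fa_t$, one can efficiently compute generators of $\Sel(F;\fa_1,\ldots,\fa_t)$.
\end{Th}

\begin{proof}
Prepare $F$ and $L=\widetilde Fk$, and let $S$ consist of $S_0$ and the primes dividing $\Delta_L$.
Let $\cA\subseteq J_S$ be spanned by the prime-to-$S$ parts of all the $\Gal(L/\QQ)$-conjugates of the $\fa_i\cO_L$.
Compute the space $X$ of Proposition~\ref{main prop}.

Let $H=\Gal(L/F)$.
Proposition~\ref{relations prop} gives the action of $H$ on $X$, and hence $X^H$.
By Lemmas~\ref{small codimension} and~\ref{descent lemma}, we find a basis for the subspace of $X^H$ which comes from $W(F)$.
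We list all preimages in $W(F)$ of the members of this basis and of $0$.
They generate the full preimage of $X$, which contains $\Sel(F;\fa_1,\ldots,\fa_t)$.
The required subgroup is then obtained from the relations in $J(F)$ among the divisors of these generators and the $\fa_i$.
\end{proof}

\begin{cor}
\label{division corollary}
With the same input, one can efficiently compute the relations among the classes of the $\fa_i$ in $\Cl(F)/p\Cl(F)$.
Given such a relation $(m_i)$ with $0\leq m_i<p$, one can efficiently find $\gamma\in F^\times$ and an integral ideal $\fc$ of norm $O(|\Delta_F|^{1/2})$ with
\[
\prod_i\fa_i^{m_i}=(\gamma)\,\fc^p.
\]
\end{cor}

\begin{proof}
Let $\beta_j$ be the generators given by Theorem~\ref{selmer theorem}.
A tuple $(m_i)$ is a relation in $\Cl(F)/p\Cl(F)$ if and only if it extends to a relation in $J(F)$ among the $\fa_i$ and the $(\beta_j)$.
Lemma~\ref{ideal lemma} gives these relations and the corresponding $p$-th root $\fc$.
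To make $\fc$ integral and small, apply Theorem~\ref{tools}(v) to $\fc^{-1}$ and change $\gamma$ by a $p$-th power.
\end{proof}

\section{\texorpdfstring{The $p$-class group via repeated division}{The p-class group via repeated division}}
\label{sec: class group}

The exponent of $\Cl(F)[p^\infty]$ is not bounded, so the number of divisions by $p$ is not bounded either.
The bound on $\fc$ in Corollary~\ref{division corollary} keeps the data small throughout.
The procedure below follows the one used for quadratic fields in \cite{Sha71, Lag80a, BS96}.

\begin{Th}
\label{class group theorem}
Given an admissible field $F$, one can efficiently compute
\begin{enumerate}[\textup{(}i\textup{)}]
\item ideals $\fb_1,\ldots,\fb_r$ and positive integers $e_1,\ldots,e_r$ such that $[\fb_i]$ has order $p^{e_i}$ and
\[
\Cl(F)[p^\infty]=\langle[\fb_1]\rangle\oplus\cdots\oplus\langle[\fb_r]\rangle;
\]
\item the coordinates in this basis of the $p$-primary part of the class of a given ideal;
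\item generators for the image of $\cO_F^\times$ in $W(F)$.
\end{enumerate}
\end{Th}

\begin{proof}
Minkowski's bound gives $|\Cl(F)|\leq|\Delta_F|^n$.
Let $M$ be the least positive integer with $p^M\geq|\Delta_F|^n$.
Then $p^M$ kills $\Cl(F)[p^\infty]$.

Theorem~\ref{selmer theorem}, with no ideals, gives generators $\beta_1,\ldots,\beta_t$ of $\Sel(F)$.
Set $\fb_i=(\beta_i)^{1/p}$ and $e_i=1$.
We modify these data while preserving the property
\begin{equation}
\label{invariant}
\tag{$\star$}
(\beta_i)=\fb_i^{p^{e_i}}\textrm{ for all }i,\textrm{ and the classes of the }\beta_i\textrm{ generate }\Sel(F).
\end{equation}
We do not store the numbers $\beta_i$, which become very large.
We store only their classes in $W(F)$, as linear combinations of the original generators.

Call an index $i$ \emph{active} if $e_i\leq M$.
Suppose that the ideals with active index are dependent in $\Cl(F)/p\Cl(F)$.
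Corollary~\ref{division corollary} detects this and provides an equation
\[
\prod_j\fb_j^{m_j}=(\gamma)\,\fc^p,
\]
where $j$ runs over a non-empty set of active indices and $0<m_j<p$.
Choose $i$ in this set for which $e=e_i$ is largest, and make the replacements
\[
\fb_i\leftarrow\fc,\qquad e_i\leftarrow e+1,\qquad \beta_i\leftarrow\gamma^{-p^e}\prod_j\beta_j^{m_jp^{e-e_j}}.
\]
The new $\beta_i$ generates $\fc^{p^{e+1}}$.
Its class is a linear combination of the old classes in which the old $\beta_i$ has coefficient $m_i\neq 0$.
So \eqref{invariant} still holds.

Each step increases $\sum e_i$ by one, so there are at most $tM$ steps.
Every ideal which occurs is either an initial one or is integral of norm $O(|\Delta_F|^{1/2})$.
The whole procedure is therefore efficient.
When it stops, the active $\fb_i$ are independent in $\Cl(F)/p\Cl(F)$.
\medskip

\emph{Claim:} The active pairs $(\fb_i,e_i)$ satisfy (i), and the classes of the inactive $\beta_i$ satisfy (iii).
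\medskip

\emph{Justification:}
By \eqref{invariant}, every $[\fb_i]$ has $p$-power order.
If $i$ is inactive, then $e_i=M+1$ and $\fb_i^{p^M}$ is principal.
So $\beta_i$ is a unit times a $p$-th power.
By \eqref{selmer sequence}, the classes $p^{e_i-1}[\fb_i]$ with $i$ active then generate $\Cl(F)[p]$.

Let $r$ be the $p$-rank of $\Cl(F)$.
We have just shown that there are at least $r$ active indices, and independence shows that there are at most $r$.
Hence the active $[\fb_i]$ form a basis of $\Cl(F)/p\Cl(F)$, and the active $p^{e_i-1}[\fb_i]$ form a basis of $\Cl(F)[p]$.
The map
\[
\bigoplus_{i\textrm{ active}}\ZZ/p^{e_i}\ZZ\longrightarrow\Cl(F)[p^\infty]
\]
is surjective by the first fact and injective by the second.
The second fact also shows that the kernel of $\Sel(F)\to\Cl(F)[p]$ is spanned by the inactive $\beta_i$.
This proves the claim.
\medskip

It remains to prove (ii).
Number the active indices $1,\ldots,r$, and let $\fa_0$ be the given ideal.
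Applying Corollary~\ref{division corollary} to $\fa_j,\fb_1,\ldots,\fb_r$ gives a small ideal $\fa_{j+1}$ and integers $m_{ij}$ with
\[
[\fa_j]+\sum_im_{ij}[\fb_i]=p[\fa_{j+1}].
\]
After $M$ steps, we have $[\fa_0]\equiv-\sum_i\big(\sum_{j<M}p^jm_{ij}\big)[\fb_i]$ modulo $p^M\Cl(F)$.
Since $p^M\Cl(F)$ is the prime-to-$p$ part of $\Cl(F)$, this gives the coordinates.
\end{proof}

\begin{cor}
\label{pure corollary}
Fix $p$.
Given the factorization of an integer $m>1$ which is not a $p$-th power, one can efficiently compute the $p$-class groups of $\QQ(m^{1/p})$ and $F=\QQ(\zeta_p,m^{1/p})$.
One can also efficiently decide whether $\zeta_p$ is the norm to $K=\QQ(\zeta_p)$ of a unit of $F$.
\end{cor}

\begin{proof}
Both fields are admissible when $k\supseteq K$ and $n=p(p-1)$.
The discriminants of the orders $\ZZ[m^{1/p}]$ and $\ZZ[\zeta_p,m^{1/p}]$ are divisible only by primes dividing $pm$.
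So Theorem~\ref{class group theorem} applies.

The group of norms of units of $F$ contains $\cO_K^{\times p}$, and $\cO_K^\times/\cO_K^{\times p}$ embeds in $W(K)$.
So $\zeta_p$ is the norm of a unit if and only if its class in $W(K)$ lies in the span of the norms of the elements given by Theorem~\ref{class group theorem}(iii).
This is decided by Lemma~\ref{base field lemma}(i) for the field $K$.
\end{proof}

\section{The rank of the Eisenstein Hecke algebra via Galois deformations}
\label{sec: eisenstein}

The aim of this section is to prove Theorem~\ref{thm B}.
We first construct the fields through which the relevant Galois representations factor.

\subsection{Extensions with restricted ramification}
Let $\Sigma$ be a finite set of primes containing $p$ and the primes dividing $\Delta_k$.
Set $k_0=k$, and let $k_{i+1}$ be the maximal elementary abelian $p$-extension of $k_i$ unramified outside $\Sigma$.
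Each $k_i$ is Galois over $\QQ$.

\begin{prop}
\label{tower prop}
Suppose that $r$ and $|\Sigma|$ are bounded.
Given $\Sigma$, one can efficiently construct and prepare $k_r$.
One can also efficiently compute $\Gal(k_r/\QQ)$, together with its decomposition and inertia subgroups at the primes above $\Sigma$.
\end{prop}

\begin{proof}
By Kummer theory, the Galois group of the maximal pro-$p$ extension of $k$ unramified outside $\Sigma$ has a bounded number of generators.
By Schreier's inequality, so does each of its open subgroups of bounded index.
It follows by induction that $[k_i:k]$ is bounded for $i\leq r$.

Suppose that $k_i$ has been prepared.
The field $k_{i+1}$ is obtained by adjoining the $p$-th roots of the elements of $\Sel(k_i;\fq_1,\ldots,\fq_t)$, where the $\fq_j$ are the primes above $\Sigma$.
Theorem~\ref{selmer theorem} and Proposition~\ref{relations prop} give a basis $(\beta_j)$ of this group, and it has boundedly many members.
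So we can construct $k_{i+1}$.

Use Lemma~\ref{ideal lemma} to write the part of $(\beta_j)$ prime to $\Sigma$ as $\fb_j^p$, and form the lattice
\[
\prod_j\Big(\sum_{a=0}^{p-1}\fb_j^{-a}\beta_j^{a/p}\Big)\subseteq k_{i+1}.
\]
Locally at a prime outside $\Sigma$, it is the ring obtained from $\cO_{k_i}$ by adjoining $p$-th roots of units, and this ring is \'etale.
So its left order is maximal outside $\Sigma$, and $k_{i+1}$ can be prepared.
The Galois group and its subgroups are then given by Theorem~\ref{tools}.
\end{proof}

\subsection{Deciding the rank}
Let $p\geq 5$ and let $N\equiv 1\pmod p$ be prime.
Write $\chi$ for the cyclotomic character.
Let $\overline\rho=\overline\chi\oplus 1$ act on $\overline V=\Fp^2$.
Fix a line $\overline\ell\subseteq\overline V$ which is not Galois stable, and an inertia group $I_N\subseteq G_\QQ$ at $N$.

For an Artinian local ring $A$ with residue field $\Fp$, consider the triples $(V,\ell,\rho)$ deforming $(\overline V,\overline\ell,\overline\rho)$.
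Here $V$ is a free $A$-module of rank two, $\ell$ is a direct summand of rank one, and $\rho\colon G_\QQ\to\GL(V)$ is continuous.
We impose the following conditions:
\begin{enumerate}[(D1)]
\item $\rho$ is unramified outside $p$ and $N$, and $\det\rho=\chi$;
\item $I_N$ acts trivially on $\ell$;
\item $\rho|_{G_{\QQ_p}}$ comes from a finite flat group scheme over $\ZZ_p$.
\end{enumerate}
Let $R$ be the universal ring of this deformation problem.
Calegari and Emerton identify $R$ with the Eisenstein completion of the Hecke algebra of all weight $2$ forms on $\Gamma_0(N)$.
They deduce the following; see \cite[Theorem~1.5 and its corollary]{CE05}.

\begin{theorem*}[Calegari--Emerton]
The rank $g_p(N)$ is the largest integer $g$ for which there is a surjection $R\to\Fp[X]/(X^{g+1})$.
\end{theorem*}

\begin{Th}
\label{eisenstein theorem}
Fix a prime $p\geq 5$ and an integer $r\geq 1$.
Given a prime $N\equiv 1\pmod p$, one can efficiently decide whether $g_p(N)\geq r$.
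\end{Th}

\begin{proof}
Set $A=\Fp[X]/(X^{r+1})$.
A local homomorphism $R\to A$ is surjective if and only if its reduction modulo $X^2$ does not factor through $\Fp$.
Thus $g_p(N)\geq r$ if and only if there is a triple over $A$ which satisfies (D1)--(D3) and is a non-trivial deformation modulo $X^2$.

We first choose $k$.
The field $\QQ_p$ has only finitely many extensions of each degree.
So all continuous homomorphisms $G_{\QQ_p}\to\GL_2(A)$ are trivial on the Galois group of a single finite extension of $\QQ_p$.
By Krasner's lemma, there are a Galois number field $k\ni\zeta_{4p}$ and a prime $\fp\mid p$ such that $k_\fp$ contains this extension.
All these homomorphisms then factor through the decomposition group $D_\fp\subseteq\Gal(k/\QQ)$.
The field $k$, the prime $\fp$, and the finite list of those homomorphisms $D_\fp\to\GL_2(A)$ which satisfy (D3) depend only on $p$ and $r$.
We treat them as fixed data.

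Let $\Sigma$ consist of $N$ and the primes dividing $\Delta_k$, and let $(V,\ell,\rho)$ satisfy (D1).
Since $\zeta_p\in k$, the group $\rho(G_k)$ lies in the kernel of $\GL_2(A)\to\GL_2(\Fp)$.
The congruence subgroups filter this kernel with $r$ elementary abelian quotients.
Hence $\rho$ factors through $\Gal(k_r/\QQ)$.

Compute $\Gal(k_r/\QQ)$ by Proposition~\ref{tower prop}.
It has bounded order, so we can list all homomorphisms from it to $\GL_2(A)$ which lift $\overline\rho$, and all $\ell$ which lift $\overline\ell$.
Conditions (D1) and (D2) are read off from the inertia groups and the action on $\zeta_p$.
For (D3), restrict $\rho$ to the decomposition group of a prime above $\fp$.
The restriction factors through $D_\fp$, and we consult the fixed list.
Triviality modulo $X^2$ is a bounded check as well.
\end{proof}

\begin{thebibliography}{CFOSS15}

\bibitem[BDS93]{BDS93}
E.~Bach, J.~Driscoll, and J.~Shallit, \emph{Factor refinement}, J. Algorithms \textbf{15} (1993), 199--222.

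\bibitem[BS96]{BS96}
W.~Bosma and P.~Stevenhagen, \emph{On the computation of quadratic $2$-class groups}, J. Th\'eor. Nombres Bordeaux \textbf{8} (1996), 283--313.

\bibitem[Buc90]{Buc90}
J.~Buchmann, \emph{A subexponential algorithm for the determination of class groups and regulators of algebraic number fields}, S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Birkh\"auser, 1990, pp.~27--41.

\bibitem[CE05]{CE05}
F.~Calegari and M.~Emerton, \emph{On the ramification of Hecke algebras at Eisenstein primes}, Invent. Math. \textbf{160} (2005), 97--144.

\bibitem[CFOSS15]{CFOSS15}
J.~E. Cremona, T.~A. Fisher, C.~O'Neil, D.~Simon, and M.~Stoll, \emph{Explicit $n$-descent on elliptic curves III. Algorithms}, Math. Comp. \textbf{84} (2015), 895--922.

\bibitem[Ger76]{Ger76}
F.~Gerth, \emph{On $3$-class groups of cyclic cubic extensions of certain number fields}, J. Number Theory \textbf{8} (1976), 84--98.

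\bibitem[Gra73]{Gra73}
G.~Gras, \emph{Sur les $\ell$-classes d'id\'eaux dans les extensions cycliques relatives de degr\'e premier $\ell$}, Ann. Inst. Fourier \textbf{23} (1973), no.~3, 1--48.

\bibitem[Hal05]{Hal05}
S.~Hallgren, \emph{Fast quantum algorithms for computing the unit group and class group of a number field}, Proc. 37th ACM Symposium on Theory of Computing, 2005, pp.~468--474.

\bibitem[ILR13]{ILR13}
G.~Ivanyos, \'A.~Lelkes, and L.~R\'onyai, \emph{Improved algorithms for splitting full matrix algebras}, JP J. Algebra Number Theory Appl. \textbf{28} (2013), 141--156.

\bibitem[IR93]{IR93}
G.~Ivanyos and L.~R\'onyai, \emph{Finding maximal orders in semisimple algebras over $\QQ$}, Comput. Complexity \textbf{3} (1993), 245--261.

\bibitem[IRS12]{IRS12}
G.~Ivanyos, L.~R\'onyai, and J.~Schicho, \emph{Splitting full matrix algebras over algebraic number fields}, J. Algebra \textbf{354} (2012), 211--223.

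\bibitem[Kut19]{Kut19}
P.~Kutas, \emph{Splitting quaternion algebras over quadratic number fields}, J. Symbolic Comput. \textbf{94} (2019), 173--182.

\bibitem[Lag80a]{Lag80a}
J.~C. Lagarias, \emph{Worst-case complexity bounds for algorithms in the theory of integral quadratic forms}, J. Algorithms \textbf{1} (1980), 142--186.

\bibitem[Lag80b]{Lag80b}
J.~C. Lagarias, \emph{On the computational complexity of determining the solvability or unsolvability of the equation $X^2-DY^2=-1$}, Trans. Amer. Math. Soc. \textbf{260} (1980), 485--508.

\bibitem[Lec21]{Lec21}
E.~Lecouturier, \emph{Higher Eisenstein elements, higher Eichler formulas and rank of Hecke algebras}, Invent. Math. \textbf{223} (2021), 485--595.

\bibitem[Len92]{Len92}
H.~W. Lenstra, Jr., \emph{Algorithms in algebraic number theory}, Bull. Amer. Math. Soc. \textbf{26} (1992), 211--244.

\bibitem[LLL82]{LLL82}
A.~K. Lenstra, H.~W. Lenstra, Jr., and L.~Lov\'asz, \emph{Factoring polynomials with rational coefficients}, Math. Ann. \textbf{261} (1982), 515--534.

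\bibitem[Maz77]{Maz77}
B.~Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{47} (1977), 33--186.

\bibitem[Mer96]{Mer96}
L.~Merel, \emph{L'accouplement de Weil entre le sous-groupe de Shimura et le sous-groupe cuspidal de $J_0(p)$}, J. Reine Angew. Math. \textbf{477} (1996), 71--115.

\bibitem[Rei03]{Rei03}
I.~Reiner, \emph{Maximal orders}, Oxford University Press, 2003.

\bibitem[SS19]{SS19}
K.~Schaefer and E.~Stubley, \emph{Class groups of Kummer extensions via cup products in Galois cohomology}, Trans. Amer. Math. Soc. \textbf{372} (2019), 6927--6980.

\bibitem[Sha71]{Sha71}
D.~Shanks, \emph{Gauss's ternary form reduction and the $2$-Sylow subgroup}, Math. Comp. \textbf{25} (1971), 837--853.

\bibitem[WWE20]{WWE20}
P.~Wake and C.~Wang-Erickson, \emph{The rank of Mazur's Eisenstein ideal}, Duke Math. J. \textbf{169} (2020), 31--115.

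\end{thebibliography}

\end{document}
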